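# Massless Spin-1 Majorana Fermions in a Quantum S = 1/2 Heisenberg Antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-dimensional S = 1/2 Heisenberg antiferromagnet is constructed whose ground state is proven to be a gapless spin liquid. The Hamiltonian contains only two-spin exchange. Its couplings are nonnegative, periodic, of finite range and independent of the system size. Certain permutations of the spins are exactly conserved $Z_2$ Wilson loops. No local observable has long range order, spin correlations fall off as the fourth power of distance, and the long-distance excitations are S = 1 Majorana fermions with a conical spectrum. No mean field approximation or large-$n$ limit is used.

---

A magnet that fails to order at zero temperature can have excitations quite unlike spin waves. Anderson proposed that S = 1/2 Heisenberg antiferromagnets can form such liquids [1]. Tsvelik wrote the spins as bilinears of three Majorana fermions and concluded that the excitations are real fermions of spin 1 in a $Z_2$ gauge field [2]. His conclusion is conditional: it assumes exchange integrals for which a mean field saddle point is stable, and none are exhibited.

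Later work has either kept the mean field approximation [3] or changed the interaction. Building on Kitaev's model [4], Yao and Lee obtained spin-1 Majorana fermions exactly [5]. Their model and its SU(2)-invariant relatives [6] need multispin or spin-orbital couplings, and the effect of perturbations has been studied by approximate methods [7]. A Dirac phase has been proven for a $Z_2$ gauge theory with elementary fermions [8]. Heisenberg models can simulate other Hamiltonians [9], but with size-dependent couplings and an error that leaves the infrared behavior undetermined. For the standard frustrated lattices the existence of a gapless liquid is unsettled [10]. I know of no earlier proof of one in a two-dimensional antiferromagnet with two-spin exchange only.

In this Letter I give such a proof, and the excitations are the ones predicted in Ref. 2. The idea is to realize Kitaev's loop operators as symmetries of the exchange graph. Exact local symmetries of anisotropic two-body models appear in Ref. 11, graphs with automorphisms along cycles in Ref. 12, and $\Gamma$-matrix versions of Kitaev's model in Ref. 13. The flux is fixed by reflection positivity [14,15]. The infrared analysis adapts the method developed for graphene [16] and is carried out below. I begin with the Hamiltonian.

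Let $\Gamma^1,\dots,\Gamma^9$ be real symmetric anticommuting $16\times16$ matrices with $(\Gamma^\mu)^2=1$ and $\Gamma^1\cdots\Gamma^9=1$. (Time reversal requires real matrices, which is why three Pauli matrices will not do.) They generate a group $G$ of order 512. Its only irreducible representation in which the element $-1$ acts as $-1$ is $\mathbb C^{16}$. Conjugation by $\mathcal R=(1+\Gamma^1\Gamma^2)/\sqrt2$ sends $(\Gamma^1,\Gamma^2)$ to $(-\Gamma^2,\Gamma^1)$ and fixes the other $\Gamma^\mu$. The group $\tilde G=\langle G,\mathcal R\rangle$ has 1024 elements.

Choose a real unit vector $\xi$ with $\sum_\mu\Gamma^\mu\xi=3\xi$. Anticommutation gives $\langle\xi,\Gamma^\mu\xi\rangle=1/3$. For $g,g'\in\tilde G$ put
$$\theta_\mu(g)=3\langle g\xi,\Gamma^\mu g\xi\rangle=\pm1,\qquad \Pi_{gg'}=\tfrac1{64}\langle g\xi,g'\xi\rangle .$$

A *cluster* consists of one spin-1/2 $\mathbf s_g$ for each $g\in\tilde G$, with sum $\mathbf T$, and 1021 further spins 1/2, with sum $\mathbf T'$. Write $\mathbf S=\mathbf T+\mathbf T'$ and define
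$$h=a_1\mathbf S^2-a_2\mathbf T'^2-a_3\mathbf T^2-a_4\sum_{g\ne g'}\Pi_{gg'}\,\mathbf s_g\cdot\mathbf s_{g'}+{\rm const}, \tag{1}$$
$$\mathbf V^\mu=-a\sum_g\theta_\mu(g)\mathbf s_g,\qquad \mathbf V^0=a\Big(\mathbf T+\frac{1024}{1021}\mathbf T'\Big),\qquad a=\frac{9\cdot511}{512}. \tag{2}$$
Fix $a_1\gg a_2\gg a_3\gg a_4\gg1$, and choose the constant so that $h$ has lowest eigenvalue 0. Then its gap is at least 1 and all its exchange integrals are positive.

Place the clusters on a honeycomb lattice. The cells are the points $\mathbf x\in\mathbb Z^2$ with $x_1+x_2$ even, and each contains sites $A$ and $B$. Join $A(\mathbf x)$ to $B(\mathbf x+(1,1))$ and $B(\mathbf x+(-1,1))$ by edges labelled $\mu=1$ and $2$, with $t_e=1$. These edges form horizontal zigzag chains. Join $A(\mathbf x)$ to $B(\mathbf x)$ by seven parallel edges labelled $3,\dots,9$, with $t_e=1/7$. On the $L\times L$ torus, with $L$ even and large, the Hamiltonian is
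$$H=\frac1\varepsilon\sum_ih_i+\sum_{e=(ij),\ {\rm label}\ \mu}t_e\big(\mathbf V_i^\mu\cdot\mathbf V_j^\mu+\mathbf V_i^0\cdot\mathbf V_j^0\big). \tag{3}$$
Since $1+\theta_\mu(g)\theta_\mu(g')\ge0$, this is, up to a constant, $\sum J(r,r')\,\mathbf s_r\cdot\mathbf s_{r'}$ with all $J\ge0$.

For $k\in\tilde G$ let $U(k)$ be the permutation $\mathbf s_g\to\mathbf s_{kg}$. It fixes $h$ and $\mathbf V^0$, and it transforms $\mathbf V^\mu$ as conjugation by $k$ transforms $\Gamma^\mu$. For an edge and a path $C=(e_1,\dots,e_m)$ define
$$K_e=U_i(\Gamma^\mu)U_j(\Gamma^\mu),\qquad K(C)=K_{e_1}\cdots K_{e_m}.$$
For a closed path write $W(C)=K(C)$. At each site of a loop, $W(C)$ reverses just the two vectors $\mathbf V^\mu$ belonging to the loop's edges. Hence $[W(C),H]=0$ for every $\varepsilon$.

For a path from $i$ to $j\neq i$ define the string operator
$$\Psi^{ab}_{ij}=4\vartheta\,K(C)\,S_i^aS_j^b .$$
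Here $\vartheta=-i$ for a path from $A$ to $B$, $\vartheta=i$ from $B$ to $A$, and $\vartheta=1$ otherwise. Finally, let $\mathcal G$ be the free propagator with Fourier transform $D_\nu(k)^{-1}$, where
$$D_\nu(k)=\tfrac i2\nu_0k_0-(\nu_1+2\nu_2\cos k_1\cos k_2)\rho_y-2\nu_3\cos k_1\sin k_2\,\rho_x \tag{4}$$
and the $\rho$'s are Pauli matrices in the sublattice index. For $\nu$ near $\mathbf 1=(1,1,1,1)$ it has two conical nodes $\pm p=(0,\pm p_1,0)$, with $\cos p_1=-\nu_1/2\nu_2$.

**Theorem.** *Fix a sufficiently small $\varepsilon>0$. Every ground state of (3) has $W(C)=1$ for all contractible loops. Let $\omega$ be any $L\to\infty$ limit of ground states that are joint eigenvectors of the $W(C)$.*

*(a) The state $\omega$ is invariant under spin rotations, lattice translations and time reversal.*

*(b) The connected equal-time correlation of any two local operators at distance $R$ is $O(R^{-4})$.*

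*(c) For large imaginary time $\tau$ and large even $R$,*
$$\omega\big(\mathbf S_i(\tau)\cdot\mathbf S_i\big)\sim\frac{1+O(\varepsilon)}{16\pi^2\tau^4},\qquad \omega\big(\mathbf S_{A(0,R)}\cdot\mathbf S_{B(0,0)}\big)\sim-\frac{1+O(\varepsilon)}{\pi^2R^4}.$$
*In particular there is no spin gap.*

*(d) There is $\nu=\mathbf 1+O(\varepsilon)$ such that, for $\tau>0$,*
$$\omega(\Psi^{ab}_{ij})=\delta^{ab}\mathcal G_{ij}+O(R^{-2-1/11}),$$
$$\omega\big(\Psi^{ab}_{ij}(\tau)\Psi^{cd}_{kl}\big)=\delta^{ab}\delta^{cd}\mathcal G_{ij}\mathcal G_{kl}-\delta^{ac}\delta^{bd}\mathcal G_{ik}(\tau)\mathcal G_{jl}(\tau)+\delta^{ad}\delta^{bc}\mathcal G_{il}(\tau)\mathcal G_{jk}(\tau)+O(R^{-4-1/11}).$$
*Here $R$ is the smallest space-time distance between the end points.*

Part (d) is Wick's rule for a spin triplet of massless real fermions, stated for operators of the original spins.

The proof starts with a single cluster. Let $P$ project on its ground space.

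**Lemma 1.** *The ground space of $h$ is $\mathbb C^{16}\otimes\mathbb C^2$. On it $U(k)=k\otimes1$, $\mathbf S=\boldsymbol\sigma/2$, $P\mathbf V^\mu P=\Gamma^\mu\boldsymbol\sigma$ and $P\mathbf V^0P=0$.*

*Proof.* The four terms of (1) commute. The first three select, in turn, $S=1/2$, $T'=1021/2$ and $T=511$. The multiplets with $T=511$ have highest weight vectors $\sum_g\phi_gs_g^-|\!\uparrow\cdots\uparrow\rangle$ with $\sum_g\phi_g=0$. The rows of $\Pi$ sum to zero, so the last term acts on $\phi$ as $-a_4\Pi$ plus a constant. By Schur's lemma, $\Pi$ is the projection on the functions $\phi_g=\frac18\langle g\xi,\xi'\rangle$, $\xi'\in\mathbb C^{16}$. This gives the ground space and the action of $U$.

Since $\sum_g\theta_\mu(g)=0$, the operator $\sum_g\theta_\mu(g)s^z_g$ compresses on these vectors to
$$-\tfrac1{64}\sum_g\theta_\mu(g)|g\xi\rangle\langle g\xi|=-\Gamma^\mu/3 .$$
Indeed, the left side transforms under $G$ like $\Gamma^\mu$, and its trace against $\Gamma^\mu$ fixes the coefficient. By the Wigner–Eckart theorem, $\mathbf V^\mu$ compresses to $a\Gamma^\mu\mathbf T/(3\cdot511)$. On total spin 1/2 one has $\mathbf T\to\frac{1024}3\mathbf S$ and $\mathbf T'\to-\frac{1021}3\mathbf S$. Substitution in (2) finishes the proof. ∎

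Write $H=H'+h_i/\varepsilon+H''$, where $H'$ does not act on cluster $i$ and $H''$ contains its nine edges. The ground energy is at most $\min H'+\|H''\|$. Therefore every ground state obeys
$$\langle h_i\rangle\le2\varepsilon\|H''\|. \tag{5}$$
The operator $U_i(-1)$ is conserved, and $h_i\ge1$ where it equals $+1$. So all ground states lie in the subspace $U_i(-1)=-1$, to which I now restrict.

In this subspace the space of a cluster is $\mathbb C^{16}\otimes\mathcal K$, with $U(\Gamma^\mu)=\Gamma^\mu\otimes1$. The transformation laws force $\mathbf V^\mu=\Gamma^\mu\otimes\mathbf v^\mu$, while $h$, $\mathbf S$ and $\mathbf V^0=\mathbf v^0$ act on $\mathcal K$ alone. Following Kitaev [4], put $\Gamma^\mu=ib^\mu\gamma$, with ten Majorana operators of unit square, and impose $\Gamma^1\cdots\Gamma^9=1$ as a constraint. For $i\in A$ and $j\in B$,
$$K_e=iu_e\gamma_i\gamma_j,\qquad u_e=-ib_i^\mu b_j^\mu,\qquad W(C)=\prod_{e\in C}u_e .$$
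The $u_e=\pm1$ are conserved, and (3) becomes, without approximation,
$$H_u=\frac1\varepsilon\sum_ih_i+\sum_et_e\big(iu_e\gamma_i\gamma_j\,\mathbf v_i^\mu\cdot\mathbf v_j^\mu+\mathbf v_i^0\cdot\mathbf v_j^0\big). \tag{6}$$
The string $\Psi^{ab}_{ij}$ equals $\bar\eta_i^a\bar\eta_j^b\prod_Cu_e$, with $\bar\eta^a=2\gamma S^a$. On the ground doublet of $\mathcal K$, the $\bar\eta^a$ reduce to three Majorana operators $\eta^a=\gamma\sigma^a$, with $\sigma^a=-\frac i2\epsilon_{abc}\eta^b\eta^c$. The compression of (6) to these doublets is
$$H^0=i\sum_et_eu_e\,\eta_i^a\eta_j^a , \tag{7}$$
the effective theory of Ref. 2 and the fermionic form of the Yao–Lee model. Because (7) is gapless, the corrections to it must be controlled to all orders.

First the gauge field must be determined. Call a sector *canonical* if $W=1$ on contractible loops and $W=-1$ on the vertical loop $x_1\in\{0,1\}$. There are two canonical sectors, distinguished by $W$ on a horizontal chain.

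**Lemma 2.** *Every ground state has $W=1$ on contractible loops. For every ground state that is a joint eigenvector of the $W(C)$, there is a ground state in a canonical sector with the same reduced density matrix on half of the torus.*

*Proof.* Cut the parallel edges in the rows $x_2=0$ and $x_2=L/2$. Identify the two halves by the mirror $A(x_1,x_2)\leftrightarrow B(x_1,-x_2)$ combined with $U(\mathcal R)$, which repairs the exchange of labels 1 and 2. Rotate the lower spins by $\pi$ about the $y$ axis, and regard states as matrices $X$. Then
$$HX=H_+X+XH_+-\sum_\alpha A_\alpha XA_\alpha . \tag{8}$$
Here $H_+$ is the Hamiltonian of the upper half. The Hermitian $A_\alpha$ are the components of $\sqrt{t_e}\,\mathbf V^\mu$ and $\sqrt{t_e}\,\mathbf V^0$ on the cut edges.

Let $X_l=(XX^\dagger)^{1/2}$ and $X_r=(X^\dagger X)^{1/2}$. The polar decomposition and the Schwarz inequality give [15]
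$$2\,{\rm tr}\,X^\dagger A_\alpha XA_\alpha\le{\rm tr}(X_lA_\alpha)^2+{\rm tr}(X_rA_\alpha)^2 .$$
So if $X$ is a ground state, then $X_l$ is one too.

Consider a mirror symmetric loop with upper edges $e_1,\dots,e_m$, which crosses the cuts at sites $i,j$ along labels $\mu,\mu'$. Let $w$ be the permutation $\Gamma_i^\mu K_{e_1}\cdots K_{e_m}\Gamma_j^{\mu'}$. Reversing the order of the lower factors costs $m$ anticommutations, so
$$W(C)X=(-1)^m\,wXw^\dagger . \tag{9}$$
Contractible loops are generated by pairs of parallel edges ($m=0$) and by hexagons ($m=2$). The cut can be placed through any one of these.

Suppose a ground state has $wXw^\dagger=-X$ for such a loop. We may take $X$ Hermitian. Its positive and negative parts $X_\pm$ are exchanged by $w$, and $X_+=(X_l+X)/2$ is a nonzero ground state. Take the expectation of its eigenvalue equation (8) in a vector of $\ker X_+$. This shows that the kernel is invariant under every $A_\alpha$, and then under $H_+$. Thus the algebra $\mathcal A$ generated by these operators preserves the range of $X_+$. Since $wX_+$ has orthogonal range,
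$${\rm tr}\,(wX_+)^\dagger BX_+=0\qquad\text{for all }B\in\mathcal A. \tag{10}$$

I now find a $B\in\mathcal A$ close to $w$. Consider elements $B(\varepsilon)\in\mathcal A$ that are polynomials in $\varepsilon$ with local coefficients independent of $L$. Their values $B(0)$ form an algebra $\mathcal A_0$. Write $H_+=h_+/\varepsilon+V_+$, and call an operator diagonal if it commutes with $h_+$.

Apply to $B(\varepsilon)$ a polynomial in $\varepsilon\,{\rm ad}\,H_+$ that equals 1 at zero and vanishes at the other eigenvalues of ${\rm ad}\,h_+$ on the support of $B(0)$. This shows that $\mathcal A_0$ is closed under taking diagonal parts. If $B(0)$ is diagonal, then $[H_+,B(\varepsilon)]$ is again polynomial in $\varepsilon$. The diagonal part of its value at zero is $[V_+^{\rm diag},B(0)]$. Consequently, on the cluster ground spaces, the diagonal elements of $\mathcal A_0$ realize all products and nested commutators with $H^0_+$ of the operators
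$$q_i^\mu=\Gamma_i^\mu\sigma_i^z=ib_i^\mu\eta_i^z$$
on the cut.

For a pair of parallel edges, $w=q_i^\mu q_i^{\mu'}$. For a hexagon, $b_i^\mu$ commutes with $H_+^0$, and there is only one two-step path from $i$ to $j$. Hence $[[H^0_+,[H^0_+,q_i^\mu]],q_j^{\mu'}]$ is a nonzero multiple of $u_{e_1}u_{e_2}b_i^\mu b_j^{\mu'}=w$.

In both cases some $B(0)$ agrees with $w$ on the ground spaces of a bounded set of clusters. By (5),
$$\|(B(\varepsilon)-w)X_+\|\le{\rm const}\,\sqrt\varepsilon\,\|X_+\|$$
in Hilbert–Schmidt norm, uniformly in $L$. This contradicts (10) for small $\varepsilon$.

The vertical loop has odd $m=L-1$. If $wXw^\dagger=\pm X$, then $wX_lw^\dagger=X_l$, so $X_l$ has $W=-1$ by (9). It has the same horizontal loop as $X$ and the same reduced density matrix $XX^\dagger$. ∎

It therefore suffices to study the canonical sectors. There $u_e=1$, apart from seams that make the fermions antiperiodic vertically and periodic or antiperiodic horizontally. The inverse propagator of (7) is $D_{\mathbf 1}$, and the fermion energy is
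$$2|1+2\cos k_1e^{ik_2}|\ge2|\sin k_2|>0 .$$

At fixed $u$, the only remaining constraint is the product of the site constraints, $\prod_\mu\prod_{e\text{ of label }\mu}K_e=1$. Each seam has $L$ edges, so $\prod_eu_e=1$. The matchings with labels 1 and 2 are mirror images and define permutations of the cells of equal sign. The constraint thus reads
$$\prod_{\mathbf x}i\gamma_{A(\mathbf x)}\gamma_{B(\mathbf x)}=1. \tag{11}$$
The vacuum of (7) satisfies (11). To see this, reduce the chain couplings to zero. The energies stay positive, and one arrives at singlet dimers with $i\gamma_A\gamma_B=1$.

Next I turn the excited states of the clusters into heavy fermions. Write $\mathcal K=\mathbb C^2\oplus\mathcal K'$. Introduce fermions $f$ with one-particle space $\mathbb C^2\oplus\mathcal K'$, with energy $1/2$ on the first summand and $h-1/2$ on the second. Embed $\mathcal K$ isometrically in $\mathbb C^2\otimes{\rm Fock}$ by
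$$|s\rangle\mapsto|s\rangle\otimes|0\rangle,\qquad \phi\in\mathcal K'\mapsto2^{-1/2}\sum_{s,s'}\epsilon_{ss'}|s\rangle\otimes f_{s'}^\dagger f^\dagger(\phi)|0\rangle .$$
Represent $h$ by the free Hamiltonian $h^f$, and extend all other operators on $\mathcal K$ by zero. They become even polynomials in $\eta,f,f^\dagger$. The image of each $\mathcal K$ is invariant, and the argument for (5) shows that ground states lie in these images.

After normal ordering, (6) is the case $\lambda=1$ of
$$H(\lambda)=H^0+\varepsilon^{-1}\sum_ih_i^f+\lambda\mathcal V . \tag{12}$$
By Lemma 1, every monomial of the finite range interaction $\mathcal V$ contains an $f$ or an $f^\dagger$. I analyze the Gibbs state of (12), without the constraint (11), uniformly in $0\le\lambda\le1$ and $\beta\ge L$.

Besides translations and Hermiticity, (12) has three symmetries, all acting linearly or antilinearly on the $f$'s:

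- spin rotations, under which $\eta$ is a vector;
- time reversal, with $\gamma_B\to-\gamma_B$, so that $\eta\to-\rho_z\eta$;
- the mirror combined with the action of $\mathcal R$ on $\mathcal K$, under which $\eta\to i\rho_y\eta$.

Let $\Sigma(k)=\Sigma_0+\Sigma_x\rho_x+\Sigma_y\rho_y+\Sigma_z\rho_z$ be the kernel of an invariant quadratic action. Rotations make it proportional to $\delta^{ab}$. The other symmetries and antisymmetry give
$$\rho_z\Sigma\rho_z=-\Sigma^\dagger,\qquad \Sigma(k)^\dagger=\Sigma(-k_0,k_1,k_2),\qquad \rho_y\Sigma(k)\rho_y=\Sigma(k_0,k_1,-k_2).$$
So $\Sigma_0,\Sigma_z$ are imaginary and odd in $k_0$, while $\Sigma_x,\Sigma_y$ are real and even in $k_0$. Also $\Sigma_x,\Sigma_z$ are odd in $k_2$, and the other two are even.

The first order Taylor polynomial at $p$ therefore has four real coefficients,
$$\mathcal L\Sigma=(\Sigma_y,\ \partial_1\Sigma_y,\ \partial_2\Sigma_x,\ -i\partial_0\Sigma_0)\big|_p .$$
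For each $\ell\in\mathbb R^4$ there is a unique member $Q[\ell]$ of the linear family (4) with these data. The data at $-p$ follow from $\Sigma(-k)=-\Sigma(k)^T$. In finite volume, $\Sigma(k)$ is defined for all $k$ by transforming the kernel over the centered fundamental domain, sharing boundary points equally. This preserves the symmetries.

The estimates use one standard tool. Let $\Lambda$ be the space-time torus. For a Grassmann polynomial with antisymmetric kernels $F_q$, which are finite measures, set
$$\|F\|_{\kappa,r}=\sum_q\kappa^q\int|F_q|\,(1+r\,{\rm diam})^5 .$$
Internal indices are summed, and diam is the diameter of the set of arguments. A *bulk* polynomial is even and translation invariant; its constant term is dropped and its norm is divided by $|\Lambda|$. An *anchored* polynomial is attached to some fixed points, which are included in the diameter.

A covariance $\mathcal C$ has *Pfaffian bound* $\kappa$ if
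$$|{\rm Pf}[(e_i\cdot e_j)\mathcal C(x_i,x_j)]_{i,j\le2q}|\le\kappa^{2q}$$
for all points and all real unit vectors $e_i$. Such bounds add when covariances are added. Gram's inequality gives $\kappa^2=|\Lambda|^{-1}\sum_k\|\mathcal C(k)\|$.

A time-ordered free thermal covariance has bound 1. Indeed, the Pfaffian is a thermal average of time-ordered operators of norm at most 1 in several copies of the free system, and Hölder's inequality applies [17]. At equal times I use normal order for $f$ and the antisymmetrized product for $\eta$.

Let $\alpha$ and $\varsigma$ be the integral and the supremum of $|\mathcal C(x)|(1+r|x|)^5$. For $m\ge1$ anchored and $n$ bulk polynomials, the connected Gaussian expectation, as a function of the external field, satisfies
$$\|E^T_{\mathcal C}(F_1;\dots;F_{m+n})\|_{\kappa,r}\le(m+n)!\,8^{m+n-1}\Big(\frac\alpha{\kappa^2}\Big)^{n}\Big(\frac\varsigma{\kappa^2}\Big)^{m-1}\prod_i\|F_i\|_{3\kappa,r}. \tag{13}$$
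For $m=0$ the two middle factors are replaced by $(\alpha/\kappa^2)^{n-1}$.

To prove (13), use the tree formula [18]. It writes $E^T$ as a sum over trees on the $m+n$ vertices. Each line carries a propagator, and the remaining contractions form a Pfaffian of the above type, averaged over the $e_i$ with a probability measure. A vertex with $q$ fields and $d$ tree lines contributes at most
$$\frac{q!}{(q-d)!}(2\kappa)^{q-d}\le d!\,(3\kappa)^q\kappa^{-d}.$$
Bound $m-1$ lines that separate the anchors by $\varsigma$, and integrate the others. The weight is submultiplicative along the tree. Finally, Cayley's formula gives $\sum_{\rm trees}\prod d_i!\le(m+n)!\,8^{m+n-1}$.

Now insert local operators $O_i$ at distinct space-time points through the factor $\prod_i(1+z_iO_i)$, where $z_i$ is nilpotent and has the parity of $O_i$. Assign $d_i=1$ to odd operators and $d_i=2$ to even ones, and assume $d=\sum d_i\le4$. By Wick's theorem, the Dyson series in $\lambda$ is a Gaussian Grassmann integral. After any partial integration the integrand is a constant times
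$$\exp\Big(-V+\sum_Iz_IF_I\Big),\qquad z_I=\prod_{i\in I}z_i,$$
with $V$ bulk and $F_I$ anchored at the points in $I$. When all fields have been integrated, $F_I$ is the connected correlation function. Constants in the single-point $F_i$ do not affect those with $|I|\ge2$ and will be dropped.

Integrate the $f$'s first. Their covariance has $\alpha=O(\varepsilon)$ and $\varsigma=O(1)$. The first order term $E\mathcal V$ contains a Fermi factor at most $e^{-\beta/2\varepsilon}$. So (13) gives $\|V\|_{\kappa,1}=O(\varepsilon)$ for any fixed $\kappa$. Similarly, $F_i$ is the $f$-free part of $O_i$ up to $O(\varepsilon)$, and all $F_I$ have bounded norm.

Let $\varphi$ be a smooth cutoff equal to 1 on $[0,1]$ and to 0 beyond 2, and put $\chi_0=\varphi(|k_0|)$. Integrate the covariance $(1-\chi_0)D_{\mathbf 1}^{-1}$. Its Pfaffian bound, $\alpha$ and $\varsigma$ are all $O(1)$. The result is an interaction $V^{\rm uv}$ of norm $O(\varepsilon)$. Each $F_i$ changes by its Gaussian contractions and by $O(\varepsilon)$.

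These series converge for complex $|\lambda|\le1$, and the Dyson series is entire, so the representation is exact. The remaining covariance $\chi_0D_{\mathbf 1}^{-1}$ has finite rank. From here on the integral is finite-dimensional.

Move the quadratic form with kernel $D_{\nu-\mathbf 1}$ into the Gaussian weight and subtract it from $V^{\rm uv}$. The covariance becomes $\mathcal C=\chi_0D^{-1}_{\mathbf 1+\chi_0(\nu-\mathbf 1)}$, where $\nu$ is still to be chosen. Fix a large $M$ and put
$$r_j=M^{-j},\qquad\chi_j=\varphi\big({\rm dist}(k,\pm p)/r_j\big)\quad(j\ge1).$$
Decompose $\mathcal C$ into $\mathcal C_0=(1-\chi_1)\mathcal C$ and $\mathcal C_j=(\chi_j-\chi_{j+1})\mathcal C$. Let $\tilde\chi_j$ be $\chi_j$ with the argument of $\varphi$ halved, so that $\tilde\chi_j=1$ on the support of $\chi_j$.

Vertical antiperiodicity keeps all allowed momenta at distance at least $\pi/L$ from the nodes. The decomposition therefore stops at the first $N$ with $2r_N<\pi/L$, and momentum sums are bounded by constants times the corresponding integrals. Below, $c$ and $\kappa$ are independent of $M$, while $c_M$ may depend on it. None depends on $j$, $L$, $\beta$ or $\varepsilon$.

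Since $\|\mathcal C(k)\|\le c/{\rm dist}(k,\pm p)$, the covariance $\mathcal C_j$ has Pfaffian bound $\kappa r_j$. Integration by parts and Poisson summation give, for the weight with $r=r_j$,
$$\alpha_j\le c_M/r_j,\qquad\varsigma_j\le c_Mr_j^2 .$$
For bulk polynomials and for $\ell\in\mathbb R^4$ define
$$\|V\|_j=r_j^{-3}\|V\|_{3\kappa r_j,r_j},\qquad|\ell|_j=|\ell_{(1)}|/r_j+|\ell_{(2)}|+|\ell_{(3)}|+|\ell_{(4)}| .$$

Write the interaction at scale $j$ as $V_j=\tilde\chi_jQ[\ell_j]+Y_j$, identifying kernels with quadratic forms. The first term has norm at most $c|\ell_j|_j$. Initially $Y_0=V^{\rm uv}-\tilde\chi_0Q[\mathcal LV^{\rm uv}]$, so $\|Y_0\|_0\le\delta$ with $\delta=c\varepsilon$.

Integrating $\mathcal C_j$ gives $\tilde\chi_jQ[\ell_j]+Y'_j$. When $\|V_j\|_j$ is small, (13) gives
$$n_j:=r_j^{-3}\|Y_j'\|_{\kappa r_j,r_j}\le\|Y_j\|_j+c_M\|V_j\|_j^2 . \tag{14}$$
Let $\Sigma$ be the quadratic kernel of $Y_j'$ and put $y_j=\mathcal L\Sigma$. Define $Y_{j+1}$ by replacing $\Sigma$ with $\tilde\chi_{j+1}(\Sigma-Q[y_j])$ in $Y'_j$. If $\ell_{j+1}=\ell_j+y_j$, this step is exact on all modes that remain. Moreover,
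$$|y_j|_j\le cn_j,\qquad\|Y_{j+1}\|_{j+1}\le cn_j/M . \tag{15}$$

The first bound follows from $\int|\Sigma|(1+r_j|x|)^5\le cr_jn_j$. For the second, terms with at least four fields gain a factor $M^3(3/M)^4$. For the quadratic term, apply Taylor's formula to the Fourier transform of the cutoff. The weighted $L^1$ norm of $\tilde\chi_{j+1}$ times the Taylor remainder of $\Sigma$ is at most
$$c\int|\Sigma(x)|\min(1,r_{j+1}|x|)^2(1+r_{j+1}|x|)^5\le cM^{-2}r_jn_j .$$
The Taylor remainder of $Q[y_j]$ contributes at most $cr_{j+1}^2n_j$. Periodization does not increase these norms. Multiplication by the normalization $c/r_{j+1}$ gives (15).

It remains to choose $\nu$. Treat $\nu,\ell_0,\dots,\ell_{N-1}$ as independent variables in the compact convex set
$$|\nu-\mathbf 1|\le c''\delta,\qquad|\ell_j|_j\le c'\delta r_j^{1/2} .$$
Take $M$ large and then $\delta$ small. Induction with (14) and (15) gives
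$$\|Y_j\|_j\le\delta r_j^{1/2},\qquad|y_j|_j\le2c\delta r_j^{1/2}.$$
Define new variables by
$$\ell_j^{\rm new}=-\sum_{i=j}^{N-1}y_i,\qquad D_{\nu^{\rm new}-\mathbf 1}=Q[\mathcal LV^{\rm uv}-\ell_0].$$
Since $|y_i|_j\le|y_i|_i$ for $i\ge j$, this map preserves the set when $c'=4c$ and $c''$ is large enough. It is continuous, because all the series converge uniformly. At a Brouwer fixed point both $\ell_{j+1}=\ell_j+y_j$ and the initial condition hold. The flow is then exact, and
$$\nu=\mathbf 1+O(\varepsilon),\qquad\|V_j\|_j\le c\varepsilon r_j^{1/2}. \tag{16}$$

Now follow the inserted operators, using the norm $\|\cdot\|_{3\kappa r_j,r_j}$. Constants may now depend on $M$ and on the operators. Split a single-point $F_{i,j}$ into its leading part, with $d_i$ fields, and the rest, which has at least $d_i+2$ fields. Denote their norms by $r_j^{d_i}A_j$ and $r_j^{d_i}B_j$. The Gaussian integration leaves the leading part unchanged, up to a constant. By (13) and (16),
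$$A_{j+1}\le A_j+9E_j,\qquad B_{j+1}\le81M^{-2}E_j,\qquad E_j=B_j+c_M\varepsilon r_j^{1/2}(A_j+B_j).$$
Thus $A_j$ is bounded and $E_j\le c(B_0+\varepsilon A_0)r_j^{1/2}$. The leading kernel is its initial value plus increments whose weighted total variation at scale $j$ is $O(r_j^{1/2})$.

For $O_i=\bar\eta^a$ or $S^a$, we have $B_0=O(\varepsilon)$. In these cases the leading kernel stays within $O(\varepsilon)$ of that of $\eta^a$ or $-\frac i4\epsilon_{abc}\eta^b\eta^c$, respectively.

Suppose the points are at mutual distances at least $R$, and put $d_I=\sum_{i\in I}d_i$. For $|I|\ge2$,
$$\|F_{I,j}\|_{3\kappa r_j,r_j}\le c\,r_j^{d_I}\qquad\text{as long as }r_jR\ge1 . \tag{17}$$
This follows by induction on $|I|$ and $j$. By (13), one integration multiplies the old norm by at most 2 and adds $O(r_j^{d_I})$ from the proper partitions of $I$. Passing to the next weight gains $(2/M)^5$, whereas $r_j^{d_I}$ decreases by at most $M^{-4}$.

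A first consequence is uniqueness. At fixed $L$, apply (17) with $j=N$ to any two even operators separated by a time $\tau$. Their connected correlation is $O(\tau^{-5})$, uniformly in $\beta\ge\max(L,2\tau)$. Let $\beta\to\infty$ and then $\tau\to\infty$. For the ground state projection $P_0$ we obtain
$${\rm tr}(P_0OP_0O')\,{\rm tr}P_0={\rm tr}(P_0O)\,{\rm tr}(P_0O').$$
Every even operator therefore compresses to a scalar, so $P_0$ has rank one.

This holds for all $0\le\lambda\le1$. By continuity, the ground state at $\lambda=1$ still satisfies (11). It is thus the unique physical ground state of its canonical sector. Rotations, translations and time reversal preserve each canonical sector, so Lemma 2 gives (a).

To obtain the asymptotics, take $R$ large and $L$ much larger. Stop at a scale $j_0$ where $r=r_{j_0}$ is of order $R^{-10/11}$, and drop the weights from the anchored norms. By (17), each $F_I$ with $|I|\ge2$ now has norm $O(r^{d_I}(rR)^{-5})$. The nonleading part of each $F_i$ has norm $O(r^{d_i+1/2})$.

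The remaining integrations are bounded multilinear maps of these polynomials. Indeed, by (13) the linear part of step $j$ has norm at most $1+O(\varepsilon r_j^{1/2})$, and it shrinks the field-dependent part by at least a factor 4. Terms that merge anchored polynomials involve only their field-dependent parts, so the sum over merging scales converges geometrically. Terms containing some $V_j$ carry an additional factor $O(r^{1/2})$. Terms containing none add up to the connected Gaussian expectation with covariance $\chi_{j_0}D_\nu^{-1}$.

The connected correlation therefore equals this Gaussian expectation of the leading parts, with error
$$O\big(r^d[r^{1/2}+(rR)^{-5}]\big)=O(R^{-d-1/11}). \tag{18}$$

Two further replacements cost no more than (18). First, all momenta now lie within $2r$ of a node. There the Fourier transforms of the leading kernels differ from their final values at the nodes by
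$$O\Big(r\sum_{j\le j_0}r_j^{-1/2}+\sum_{j\ge j_0}r_j^{1/2}\Big)=O(r^{1/2}),$$
so they may be replaced by those constants. Let $\beta\to\infty$ and then $L\to\infty$ along subsequences on which $\nu$ and these constants converge. Second, restoring the scales $1\le j<j_0$ changes each propagator by $O(r^2(rR)^{-5})$, and the part of $\mathcal G$ away from the nodes decays rapidly.

Hence, up to the error (18), each $O_i$ may be replaced by a constant form of degree $d_i$ in free fields at the two nodes. Their propagators are $e^{\pm ip_1x_1}$ times functions homogeneous of degree $-2$, up to $O(|x|^{-3})$.

These limits are the correlations of $\omega$. At equal times this is Lemma 2. Finite range dynamics converges in the thermodynamic limit, so the spectral measures of local operators converge weakly, and so do their Laplace transforms.

For $\bar\eta^a$, the constant at $p$ is $\delta^{ab}$ times a sublattice matrix. Time reversal and Hermiticity make it commute with $\rho_z$, and the mirror makes it commute with $\rho_y$. It is therefore a number $Z=1+O(\varepsilon)$, and Hermiticity gives $\bar Z$ at $-p$. Replacing $\nu$ by $\nu/|Z|^2$ proves (d).

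For the spin, the leading term of $\omega(\mathbf S\cdot\mathbf S')$ is $\frac34\mathcal G^2+O(\varepsilon)R^{-4}$, and it is homogeneous along the $\tau$ and $x_2$ axes. At $\nu=\mathbf 1$ the fermion energy near a node is $2(3q_1^2+q_2^2)^{1/2}$, where $\mathbf q$ is the momentum measured from the node. The Brillouin zone has area $2\pi^2$. Fourier transformation gives
$$\mathcal G_{AA}(\tau,0,0)\sim\frac1{2\sqrt3\,\pi\tau^2},\qquad\mathcal G_{AB}(0,0,R)\sim\frac{2i}{\sqrt3\,\pi R^2},$$
which proves (c).

For (b), compress the two operators to $U_i(-1)=-1$ and expand them in monomials of the $\Gamma$'s times operators on the spaces $\mathcal K$. A monomial that anticommutes with an elementary loop has zero mean and zero correlation with any distant operator.

Any other monomial changes $u$ by a gauge transformation on a finite set of sites. Multiply it by $\Gamma^1\cdots\Gamma^9=1$ at those sites. Each edge then occurs at both of its ends or at neither, so the monomial is a product of $K_e$'s up to sign. The corresponding term is a local even fermionic operator, and the case $d_1=d_2=2$ gives $O(R^{-4})$. This completes the proof of the theorem. ∎

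The state obtained is uniform in the sense of Ref. 2, with $W(C)=1$. Part (b) excludes magnetic, dimer and chiral order at once, while (c) shows that triplet excitations reach zero energy. By (d), the ends of a string propagate as independent particles, each carrying spin 1 and obeying Fermi statistics. The three-component Majorana theory is thus the exact long-distance description of an antiferromagnet with two-spin exchange.

The construction has limitations. The unit cell contains 4090 spins, an even number, and the allowed $\varepsilon$ has not been estimated. The proof uses the permutation and mirror symmetries of the couplings, and it does not establish stability against perturbations that break them. The spectrum has Dirac points, so the existence of a Heisenberg antiferromagnet with the Majorana Fermi surface also envisaged in Ref. 2 is not settled here.

---

[1] P. W. Anderson, Mater. Res. Bull. **8**, 153 (1973); Science **235**, 1196 (1987).

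[2] A. M. Tsvelik, Phys. Rev. Lett. **69**, 2142 (1992).

[3] R. R. Biswas, L. Fu, C. R. Laumann and S. Sachdev, Phys. Rev. B **83**, 245131 (2011); G. Chen, A. Essin and M. Hermele, Phys. Rev. B **85**, 094418 (2012).

[4] A. Kitaev, Ann. Phys. **321**, 2 (2006).

[5] H. Yao and D.-H. Lee, Phys. Rev. Lett. **107**, 087205 (2011).

[6] F. Wang, Phys. Rev. B **81**, 184416 (2010); H.-H. Lai and O. I. Motrunich, Phys. Rev. B **84**, 085141 (2011).

[7] D. Churchill, E. Z. Zhang and H.-Y. Kee, npj Quantum Mater. **10**, 26 (2025); A. M. Tsvelik, arXiv:2607.07869.

[8] L. Goller and M. Porta, arXiv:2501.10065.

[9] T. Cubitt, A. Montanaro and S. Piddock, Proc. Natl. Acad. Sci. USA **115**, 9497 (2018).

[10] For the square lattice, see Y. Zhang and N. Paul, arXiv:2612.29534, and references therein.

[11] C. Chamon, D. Green and Z.-C. Yang, Phys. Rev. Lett. **125**, 067203 (2020); C. G. Brell, S. T. Flammia, S. D. Bartlett and A. C. Doherty, New J. Phys. **13**, 053039 (2011).

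[12] J.-Y. Cai, M. Fürer and N. Immerman, Combinatorica **12**, 389 (1992).

[13] C. Wu, D. Arovas and H.-H. Hung, Phys. Rev. B **79**, 134427 (2009); H. Yao, S.-C. Zhang and S. A. Kivelson, Phys. Rev. Lett. **102**, 217202 (2009).

[14] E. H. Lieb, Phys. Rev. Lett. **62**, 1201 (1989); **73**, 2158 (1994). The kernel argument in Lemma 2 comes from the first of these papers.

[15] T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988); E. H. Lieb and P. Schupp, Phys. Rev. Lett. **83**, 5362 (1999).

[16] A. Giuliani and V. Mastropietro, Commun. Math. Phys. **293**, 301 (2010). For norms of the kind used here, see A. Giuliani, V. Mastropietro and S. Rychkov, JHEP **01** (2021) 026.

[17] J.-B. Bru and W. de Siqueira Pedra, Math. Models Methods Appl. Sci. **27**, 1963 (2017); see also W. de Siqueira Pedra and M. Salmhofer, Commun. Math. Phys. **282**, 797 (2008).

[18] D. C. Brydges and T. Kennedy, J. Stat. Phys. **48**, 19 (1987); A. Abdesselam and V. Rivasseau, Lett. Math. Phys. **44**, 77 (1998).
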